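# Parallel Subgraph Isomorphism in Minor-Free Graphs with Optimal Work

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic parallel algorithm that counts the occurrences of any $k$-vertex pattern in an $n$-vertex graph excluding a fixed minor. It takes $2^{O(k/\log k)}n$ work and $O(k+\log^2 n)$ depth. Under the Exponential Time Hypothesis (ETH), the exponent is optimal already for the decision problem in planar graphs. Earlier algorithms with this exponent were sequential and superlinear in $n$, and they could count only in planar graphs. We also show that, under ETH, no subexponential algorithm exists if the excluded minor is replaced by locally linear treewidth and separators of size $O(\sqrt n)$.

## 1 Introduction

Searching a large sparse graph for a small pattern is a basic task in network analysis and circuit verification. For a pattern with $k$ vertices and a target with $n$ vertices, one would like work that is linear in $n$, the best possible dependence on $k$, and low depth.

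For planar targets, these goals have been reached separately. Dorn [8] obtains $2^{O(k)}n$ time. Nederlof [21] obtains $2^{O(k/\log k)}n^{O(1)}$ time, which matches the ETH lower bound of Bodlaender, Nederlof, and van der Zanden [5]. Gianinazzi and Hoefler [11] obtain $O(k\log^2 n)$ depth with a Monte Carlo algorithm that does $k^{O(k)}n\log n$ work. We reach all three goals at once, in every proper minor-closed family.

Two obstacles arise. First, subexponential algorithms need separators that contain few vertices of the unknown occurrence. Guessing such separators at every level of a divide-and-conquer scheme costs a polynomial factor in $n$. We work bottom-up instead and contract small pieces of the target. Each round shrinks the graph by enough to pay for most of its guesses. We charge the other guesses to pattern vertices that disappear into the contracted pieces. Second, an occurrence can be consistent with many guesses, which spoils exact counting. We correct for this by interpolating vertex weights.

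### 1.1 Preliminaries

An *occurrence* of the pattern $H$ in the target $G$ is an injective map $V(H)\to V(G)$ that preserves edges. It is *induced* if it also preserves non-edges. We fix $h\ge5$ and assume that $G$ has no $K_h$ minor. Hidden constants depend on $h$, and logarithms are binary.

**Model of Computation.** We measure work and depth on a CREW PRAM whose words have $O(\log n+k/\log k)$ bits, as needed to address the memory. Graphs are given as adjacency arrays with cross pointers. On $m$ items, prefix sums, rooting a forest, and computing depths in a forest take $O(m)$ work and $O(\log m)$ depth [13]. Components, breadth-first search (BFS) trees, and maximal independent sets take $m^{O(1)}$ work and $O(\log^2m)$ depth [13, 18].

**Minor-Free Graphs.** A *chop of period $\sigma$* runs a BFS in every component and removes the levels in one residue class modulo $\sigma$. We use two known facts.

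**Fact 1.1** ([19, 1]). *There is a constant $d$ such that every $K_h$-minor-free graph on $m$ vertices has at most $dm$ edges. Up to isomorphism, there are $2^{O(m)}$ such graphs.*

In particular, such a graph has an acyclic orientation with out-degrees at most $2d$.

**Fact 1.2** (Klein, Plotkin, and Rao [15]). *After $h$ successive chops of period $\sigma$ in a $K_h$-minor-free graph $F$, any two vertices of a remaining component have distance $O(\sigma)$ in $F$.*

### 1.2 Related Work

**Linear Time.** Eppstein [9] uses Baker's layering [2] to count occurrences in planar graphs in $k^{O(k)}n$ time, and Dorn [8] improves this to $2^{O(k)}n$. Nešetřil and Ossona de Mendez [22] obtain $f(k)n$ time, for some function $f$, in all families of bounded expansion.

**Subexponential Time.** Bodlaender et al. [5] identify isomorphic parts of the pattern, an idea we reuse in Section 3.1. Fomin et al. [10] give a randomized algorithm for connected patterns in apex-minor-free graphs. Nederlof [21] counts arbitrary patterns in planar graphs. From him we take the ideas of using separators that meet the occurrence in few vertices and of tracking the sizes of these intersections. Bentert, Fomin, and Golovach [3] find minimum-weight occurrences in planar graphs in $2^{O(k/\log k)}n^{2.49}$ time. Marx, Pilipczuk, and Pilipczuk [20] obtain randomized decision algorithms for all minor-free graphs and leave counting for future work.

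**Low Depth.** Gianinazzi and Hoefler [11] combine Baker's layering with randomized clustering. In apex-minor-free graphs, their algorithm takes $k^{O(k)}n\log^3n$ work and $k^{O(k)}\log^3n$ depth. They ask for a deterministic algorithm, for work-efficient counting, and for a smaller dependence on $k$.

### 1.3 Our Contributions

We answer these three questions. Table 1 compares the bounds. To our knowledge, our work bound is new even for deciding the problem sequentially in planar graphs. Section 4 shows that the result cannot be extended to all families of locally linear treewidth.

| | Targets | Work | Depth | Counts |
|---|---|---|---|---|
| Dorn [8] | planar | $2^{O(k)}n$ | sequential | yes |
| Gianinazzi, Hoefler$^\star$ [11] | planar | $k^{O(k)}n\log n$ | $O(k\log^2n)$ | no |
| Nederlof [21] | planar | $2^{O(k/\log k)}n^{O(1)}$ | sequential | yes |
| Bentert et al. [3] | planar | $2^{O(k/\log k)}n^{2.49}$ | sequential | no |
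| Marx et al.$^\star$ [20] with [5] | minor-free | $2^{O(k/\log k)}n^{O(1)}$ | sequential | no |
| **This paper** | minor-free | $2^{O(k/\log k)}n$ | $O(k+\log^2n)$ | yes |

*Table 1: Bounds for subgraph isomorphism. ($^\star$) Randomized.*

## 2 From Minor-Free Graphs to Small Pieces

We represent the problem by a minor-free graph whose nodes carry tables of partial counts. One round of the algorithm does the following:

1. Divide the graph into small pieces, and surround their boundary by several layers.
2. Branch on a layer that holds few pattern vertices.
3. Contract everything beyond this layer and compute the new tables (Section 3).

The algorithm then recurses in every branch. This gives our main result.

**Theorem 2.1.** *For every fixed $h$, a deterministic algorithm counts the occurrences, and the induced occurrences, of any pattern with $k\ge2$ vertices in a $K_h$-minor-free graph with $n$ vertices. It takes $2^{O(k/\log k)}n$ work and $O(k+\log^2n)$ depth.*

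From now on, $k$ is only an upper bound on $|V(H)|$, so we may assume that it exceeds a large constant. We also assume that $|V(H)|\le n$ and that $H$ is $K_h$-minor-free. Section 3.3 deals with other patterns. Set
$$t=\lceil k^{1/20}\rceil,\qquad N=2^{10t^2},\qquad w=\lfloor k/t\rfloor+h.$$
We count in a prime field $\mathbb F$ with more than $k+1$ elements.

### 2.1 Weighted Instances

Let $\hat H$ be $H$ with every edge subdivided once, so $V(\hat H)=V(H)\cup E(H)$. Let $R$ be the commutative polynomial ring over $\mathbb F$ with an indeterminate $x_a$ for each $a\in V(\hat H)$, subject to $x_a^2=0$. Write $x^T=\prod_{a\in T}x_a$.

An *instance* has a bipartite graph $Q$ whose nodes are *variables* and *factors*. The neighbors of a factor form its *scope*. A *match* $\phi$ is an injective partial map from $V(H)$ to the variables, and it *occupies* the variables in its image. A set $T$, and the monomial $x^T$, are *closed for $\phi$* if $T$ is a union of components of $\hat H-\operatorname{dom}\phi$. The instance also specifies:

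- For each factor $f$, a *table*. It assigns to each match $\phi$ on the scope a linear combination $f(\phi)$ of monomials closed for $\phi$. We apply $f$ to other matches by restricting them to the scope.
- A *weight* $z(v,a)\in\mathbb F$ for each variable $v$ and each $a\in V(H)$.
- A *quota* $\kappa\le k$, a set $P\subseteq V(H)$, and a division of the variables into *free* and *reserved* ones.

Put $z(\phi)=\prod_{a\in\operatorname{dom}\phi}z(\phi(a),a)\,x_a$. The *value* of the instance is the coefficient of $x^{V(\hat H)}$ in
$$\sum_{|\operatorname{dom}\phi|=\kappa}z(\phi)\prod_f f(\phi).$$
Deleting a variable whose weights all vanish preserves the value. Every instance must satisfy three invariants:

- **(I1)** $Q$ is $K_h$-minor-free. Every scope has at most $w$ variables, and fewer than $h$ of them are free.
- **(I2)** $|P|\le(k-\kappa)/t$.
- **(I3)** The weight $z(v,a)$ is the same for all $a\notin P$, and this common value is zero if $v$ is reserved. Moreover, $f(\phi\circ\alpha^{-1})=\alpha(f(\phi))$ for every automorphism $\alpha$ of $H$ that fixes $P$ pointwise.

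Initially, the vertices of $G$ are free variables with all weights $1$, the set $P$ is empty, and $\kappa=|V(H)|$. Each edge of $G$ becomes a factor on its endpoints. Its table is $1+x_{ab}$ if the endpoints are occupied by adjacent pattern vertices $a,b$, and $1$ otherwise. For induced occurrences, we change the entry to $0$ if they are occupied by non-adjacent vertices. The value is then the number of occurrences in $\mathbb F$.

To *scale* a variable is to multiply all its weights by the same number. Scaling preserves the invariants.

**Lemma 2.2.** *Let $\Sigma=\sum_\phi z(\phi)\Phi(\phi)$, where $\Phi(\phi)\in R$ does not depend on the weights.*

*(a) Suppose some variables $v$ have a class $c(v)\in\{1,\dots,k+1\}$. Obtain $\Sigma_s$ by scaling each of them by $1-s/c(v)$. Then class $s$ has weight zero in $\Sigma_s$, and*
$$\Sigma=\sum_{s=1}^{k+1}(-1)^{s-1}\binom{k+1}{s}\Sigma_s .$$

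*(b) Let $A_1,\dots,A_r$ be disjoint sets of variables. Consider the part of $\Sigma$ in which exactly $s_i$ variables of $A_i$ are occupied, for all $i$. It is a linear combination of the $(k+1)^r$ sums obtained by scaling each $A_i$ by some $y_i\in\{0,\dots,k\}$. The coefficients depend only on $k$, the $s_i$, and the $y_i$.*

*Proof.* A match occupies at most $k$ variables. Hence $\Sigma_s$ is a polynomial in $s$ of degree at most $k$, and $\Sigma_0=\Sigma$. Its $(k+1)$-st finite difference vanishes, which is (a). In (b), the scaled sum has degree at most $k$ in each $y_i$. Interpolation yields the coefficient of $\prod_i y_i^{s_i}$. ∎

A *piece* is a node set $C$ whose set $\partial C$ of outside neighbors contains only variables. For a match $\psi$ on variables outside $C$, define
$$g_C(\psi)=\operatorname{cl}_\psi\sum_\phi z(\phi)\prod_{f\in C}f(\psi\cup\phi).$$
Here $\phi$ ranges over the matches on the variables of $C$ whose domain avoids $\operatorname{dom}\psi$. The operator $\operatorname{cl}_\psi$ discards the monomials that are not closed for $\psi$. By (I3), $g_C$ has the symmetry required of a table.

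**Lemma 2.3.** *(a) Let $Y$ be a set of variables of a piece $C$, and let $C_1,C_2,\dots$ be the components of $C-Y$. Then*
$$g_C(\psi)=\operatorname{cl}_\psi\sum_{\phi\text{ on }Y}z(\phi)\prod_i g_{C_i}(\psi\cup\phi).$$
*The identity holds separately for each match on $Y$.*

*(b) Suppose the quota counts only variables outside $C$. Then replacing $C$ by a factor with scope $\partial C$ and table $g_C$ preserves the value.*

*Proof.* For (a), we show that the inner closure operators discard nothing that matters. Expand all products without them, and consider a nonzero term whose monomial $x^{T_0}$ is closed for $\psi$. The set $T_0$ is partitioned into the vertices matched into $C$ and one closed set $T_f$ per factor. Let $T$ be the part contributed by the nodes of $C_i$. It avoids $\operatorname{dom}(\psi\cup\phi)$.

Let $a$ be an endpoint of $e\in E(H)$. If $e\in T_f$, then $a$ belongs to $T_f$ or is matched into the scope of $f$. Thus $e\in T$ implies $a\in T\cup\operatorname{dom}(\psi\cup\phi)$. Conversely, let $a\in T$. Then $e\in T_0$, so $e$ lies in some $T_f$. The vertex $a$ is contributed only once, and all neighbors of a variable of $C_i$ lie in $C_i$. Hence $f\in C_i$ and $e\in T$. So $T$ is closed for $\psi\cup\phi$.

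Part (b) follows by the same argument with $T_0=V(\hat H)$. ∎

### 2.2 Neighborhoods and Chops

We use the excluded minor through two more lemmas. The first is standard.

**Lemma 2.4.** *Let $F$ be $K_h$-minor-free, let $U\subseteq V(F)$, and let $C_1,C_2,\dots$ be disjoint connected sets in $F-U$. At most $d|U|$ of them have $h$ or more neighbors in $U$. Moreover, each nonempty neighborhood in $U$ can be assigned an owner among its elements so that every vertex owns $O(1)$ distinct neighborhoods.*

*Proof.* Build a minor $F'$ of $F$ on $U$, starting without edges. If $C_i$ has two neighbors in $U$ that are not yet adjacent, use $C_i$ to join them. At most $d|U|$ sets are used. The neighborhood of an unused set is a clique of $F'$, so it has fewer than $h$ vertices.

Orient $F'$ acyclically with out-degrees at most $2d$. Assign a neighborhood that is a clique to its source. Every other neighborhood belongs to a used set, and we assign it to the tail of the edge that this set created. A vertex owns at most $2^{2d}+2d$ neighborhoods. ∎

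The next proof adapts the random routing argument of Bonnet et al. [6], which builds on Korhonen and Lokshtanov [16].

**Lemma 2.5.** *Let $F$ be $K_h$-minor-free with $m$ vertices, and let $\sigma,\lambda\ge2$. With $m^{O(1)}$ work and $O(\log^2m)$ depth, we can find a set $X$ of $O(\sigma^2\lambda^2)$ vertices with the following property. Any $h$ successive chops of period $\sigma$ in a subgraph of $F-X$ leave components with at most $m/\lambda$ vertices.*

*Proof.* Let $r=O(\sigma)$ be the distance from Fact 1.2. Call a ball of radius $r$ *big* if it has more than $m/\lambda$ vertices. It suffices to destroy all big balls. Put $s=3\binom h2$ and $\xi=20s^2r\lambda$.

Start with $X=\emptyset$ and run $s$ phases. In each phase, choose a maximal family of disjoint big balls of $F-X$. It has fewer than $\lambda$ members. Around each center, grow a BFS tree of depth $3r$ in $F-X$. Add to $X$ every vertex that has at least $m/\xi$ descendants, counting itself, in one of these trees. Each level of a tree contributes at most $\xi$ vertices, so $|X|=O(r^2\lambda^2)$.

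Suppose a big ball $B$ survives. In phase $i$, the ball with the same center was big and met a chosen ball. Hence some tree $T_i$ of that phase contains $B$.

Subdivide every edge of $K_h$ twice, and number the resulting edges $e_1,\dots,e_s$. Map the vertices of this graph independently and uniformly into $B$. Let $J_i$ be the union of the two paths in $T_i$ from the images of the ends of $e_i$ to the root.

If $i<j$ and $e_i,e_j$ have no common end, then $J_i$ and $J_j$ are independent. The set $J_j$ has at most $6r+2$ vertices, and none was added to $X$ in phase $i$. Each therefore lies in $J_i$ with probability at most $2\lambda/\xi$. By a union bound, some outcome makes all such pairs disjoint.

For each vertex of $K_h$, unite the sets $J_i$ of its incident edges. These unions are connected and disjoint. The sets $J_i$ of the middle edges are pairwise disjoint, and each meets exactly the two unions that it should join. This gives a $K_h$ minor, a contradiction. ∎

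In an instance, we chop only variables. A *chop with $q$ classes* roots each BFS at a variable, gives class $1+(i\bmod q)$ to the variables at distance $2i$, and removes one class. It has period $2q$.

**Observation 2.6.** *In a piece $C$, we can find a set $X_C$ of $O(q^2\lambda^2k)$ variables, of which $O(q^2\lambda^2)$ are free, with the following property. Any $h$ chops with $q$ classes in $C-X_C$ leave components with at most $\max(1,|C|/\lambda)$ nodes.*

*Proof.* Apply Lemma 2.5 to $C$, and replace each factor in $X$ by its neighbors in $C$. This isolates those factors. The size bounds follow from (I1). ∎

### 2.3 Shrinking an Instance

**Lemma 2.7.** *There is a number $\beta=k^{O(1/t)}$ such that the following holds. The value of an instance with $m\ge2$ nodes and quota $\kappa$ is a linear combination of the values of instances with at most $\max(1,m/N^{1/20})$ nodes. For each $\delta\ge0$, at most $N^{1/40}\beta^\delta$ of them have quota $\kappa-\delta$, and none has a larger quota than $\kappa$. Every new table has the form $g_C$ with $|C|\le N$, or arises by at most $h$ successive such replacements.*

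*Proof.* We proceed in six steps.

**Step 1: Divide.** Lemma A.1 gives $O(m/N^{1/10})$ nodes whose removal leaves components with at most $N$ nodes. Replace every factor in this set by its scope. The resulting set $U_0$ consists of $O(km/N^{1/10})$ variables.

**Step 2: Build a hierarchy.** Put $\lambda=k^{100h}$ and $L=\lceil\log_\lambda N\rceil$. The components of $Q-U_0$ are the *regions* of level $0$.

For a region $C$ with more than one node, take the set $X_C$ from Observation 2.6 with $q=k+1$, and call it the *bag* of $C$. Apply $h$ chops with $k+1$ classes to $C-X_C$. At each chop, branch by Lemma 2.2(a) and delete class $s$ in branch $s$. All regions of a level share the same branching. The remaining components are the children of $C$. A region with one node has no children. Its bag is that node if it is a variable, and is empty otherwise.

The regions of level $L$ are single nodes, so there are at most $(k+1)^{hL}$ branches. Fix one, and let $Q'$ be its graph. Every variable of $Q'$ outside $U_0$ lies in exactly one bag. *Label* it by the level of the bag and its position in the bag. There are $\Lambda=k^{O(1)}$ labels.

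Each region is connected in $Q$. In $Q'$, its outside neighbors lie in $U_0$ or in the bags of its ancestors. Those outside $U_0$ therefore have distinct labels.

**Step 3: Build layers.** This step iterates a marking idea from linear protrusion decompositions [14]. Put $p=\lceil t\log k\rceil+2$ and $\mathcal A_0=\emptyset$. For $j=1,\dots,p$, obtain $\mathcal A_j$ from $\mathcal A_{j-1}$ by adding every other region that has at least $h$ neighbors in $U_{j-1}$. Let $U_j$ consist of $U_0$ and the bags of all regions in $\mathcal A_j$. The *$j$-th layer* is $W_j=U_j\setminus U_{j-1}$.

By induction, $\mathcal A_j$ is closed under taking parents, so regions outside $\mathcal A_j$ avoid $U_j$. Indeed, if the parent of an added region is not in $\mathcal A_{j-1}$, then it avoids $U_{j-1}$. It inherits the $h$ neighbors and is added too.

The added regions that have no added child are disjoint. By Lemma 2.4, there are at most $d|U_{j-1}|$ of them. Hence at most $(L+1)d|U_{j-1}|$ regions are added, and
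$$|U_j|\le k^{O(p)}|U_0|\qquad\text{for all }j\le p.$$

**Step 4: Choose a layer.** Split the sum that defines the value according to the numbers $s_0,s_1,\dots,s_p,s_{p+1}$ of occupied variables in $U_0,W_1,\dots,W_p$, and the rest. Fix such a vector, and put $o_j=s_{j+1}+\dots+s_{p+1}$.

Some $j\in\{1,\dots,p\}$ satisfies $s_j\le o_j/t$. Otherwise, $o_{p-1}\ge1$ and $o_{j-1}>(1+1/t)o_j$ for all $j$, which gives $o_0\ge2^{(p-1)/t}>k$. Take the first such $j$, and put $\delta=o_j$ and $\kappa'=\kappa-\delta$.

Split the sum further according to the partial function $\gamma$ that records, for each pattern vertex matched into $W_j$, the label of its image. Its domain has size $s_j\le\delta/t$. So there are at most $\beta^\delta$ choices, where $\beta=(k\Lambda)^{1/t}$.

Given $s_j$, we enforce $\gamma$ by setting $z(v,a)=0$ for $v\in W_j$ unless $\gamma(a)$ is the label of $v$. Delete the variables of $W_j$ whose label is not in the image of $\gamma$, and declare the others reserved. Add $\operatorname{dom}\gamma$ to $P$. This preserves (I3). It also gives (I2) for the quota $\kappa'$, since
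$$(k-\kappa)/t+\delta/t=(k-\kappa')/t.$$

Now apply Lemma 2.2(b) to the sum over all matches that occupy exactly $\kappa'$ variables of $U_j$. It expresses our part as a combination of $(k+1)^{p+2}$ scaled sums. In each of them, this quota on $U_j$ is the only restriction.

**Step 5: Contract.** Replace every component $C$ of $Q'-U_j$ by a factor with table $g_C$, using Lemma 2.3(b). The new graph is a minor of $Q$.

We check the scopes. A component that is a single factor already satisfies (I1). Every other component lies in a region outside $\mathcal A_j$, so it has fewer than $h$ neighbors in $U_{j-1}$. Its neighbors in $W_j$ are reserved and have distinct labels, so at most $s_j\le k/t$ of them remain. This proves (I1).

**Step 6: Merge factors.** By Lemma 2.4, at most $d|U_j|$ factors have $h$ or more variables. We merge the others by multiplying the tables of factors with equal scopes. To avoid sorting, we use bounded adjacency-list search [4].

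Every variable cuts its list of these factors into blocks of length at most $N$. This needs at most $|U_j|+hm/N$ blocks in total. Run passes $i=1,\dots,h-1$. In pass $i$, within each block of a variable $v$, merge the surviving factors that have equal scopes in which $v$ is the $i$-th smallest variable. A merge keeps one node and deletes the others. The groups merged in one pass are disjoint.

Afterwards, each block of $v$ has at most one survivor for each scope that $v$ owns in the sense of Lemma 2.4. Finally, merge the factors with empty scope in groups of at most $N$. In total, $O(|U_j|+m/N)+1$ factors remain.

**The bounds.** We have $k^{O(p)}=N^{o(1)}$. A new instance thus has at most $mN^{-1/10+o(1)}+1$ nodes, which is at most $\max(1,m/N^{1/20})$ by integrality. Also $(k+1)^{hL}\le k^{2h}N^{1/50}$. The number of new instances with a given $\delta$ is therefore at most
$$(k+1)^{hL+2p+4}\beta^\delta\le N^{1/40}\beta^\delta. \qquad ∎$$

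## 3 Algorithm for Small Pieces

It remains to compute the tables $g_C$. A scope has at most $w$ variables, so a table has only $2^{o(k/\log k)}$ entries. We first show how to store an entry and then how to compute it.

### 3.1 Entries up to Symmetry

Fix a match $\psi$ whose domain $D$ has size $O(k/t)$. Call an element of $R$ *symmetric* if it consists of monomials closed for $\psi$ and is invariant under the automorphisms of $H$ that fix $D\cup P$ pointwise. Table entries and the elements $g_C(\psi)$ are symmetric. The following lemma uses the argument of [5].

**Lemma 3.1.** *A symmetric element is determined by $2^{O(k/\log k)}$ coefficients. Each coefficient of a product of two symmetric elements is a linear combination of $2^{O(k/\log k)}$ products of their coefficients.*

*Proof.* Let $\eta>0$ be a small constant. Call a component of $\hat H-D$ *small* if it avoids $P$, has at most $\eta\log k$ vertices, and has fewer than $h$ neighbors. Two small components have the same *type* if an automorphism of $H$ exchanges them and fixes everything else. Every other component has a type of its own.

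The coefficient of a closed monomial depends only on the vector $u$ that counts its components of each type. For symmetric elements $f$ and $g$,
$$(fg)_u=\sum_{v\le u}\ \prod_\tau\binom{u_\tau}{v_\tau}\,f_v\,g_{u-v}.$$

We bound the number of vectors. The graph $\hat H$ is $K_h$-minor-free and has $O(k)$ vertices. By Lemma 2.4 and (I2), only $O(k/\log k)$ components are not small. Each contributes a factor of $2$.

By Lemma 2.4, the small components have $O(k/t)$ distinct neighborhoods. By Fact 1.1, each neighborhood admits $2^{O(\eta\log k)}\le k^{1/40}$ types. So there are $O(k^{39/40})$ small types, and each contributes a factor of $O(k)$. ∎

### 3.2 Recursive Evaluation

Our circuits have *sum gates*, with any number of inputs and with coefficients from $\mathbb F$, and *product gates* with two inputs.

**Lemma 3.2.** *Let $C$ be a piece with at most $N$ nodes, and let $\psi$ be a match on $\partial C$ with $|\operatorname{dom}\psi|\le w$. A circuit with $2^{O(k/\log k)}$ gates and height $O(\log^2N)$ computes $g_C(\psi)$ from the tables in $C$.*

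*Proof.* Put $q=t^5$. For a single node, use the definition of $g_C$. Otherwise, proceed as follows.

1. Let $Y=X_C$ be the set from Observation 2.6 with $\lambda=2$.
2. Repeat $h$ times. Compute the $q$ classes of a chop of $C-Y$. Split the sum according to the numbers of occupied variables in the classes. For each such vector, add to $Y$ the first class with at most $k/q$ occupied variables. Keep the restriction on this class, and remove the other new restrictions by Lemma 2.2(b).
3. In every branch, apply Lemma 2.3(a) and recurse. Enumerate only matches on $Y$ that obey the kept restrictions and put no vertex outside $P$ on a reserved variable.

The omitted matches on reserved variables have weight zero, so the procedure is exact. The pieces halve in size, so the recursion has $O(\log N)=O(t^2)$ levels.

Along a chain of recursive calls, the domain of the match has size at most
$$w+|P|+O\bigl(t^2(q^2+k/q)\bigr)=O(k/t).$$
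Lemma 3.1 therefore applies throughout.

To count the calls, we encode the choices along a chain. Each level needs:

- $O(\log N)$ bits for the component;
- $O(q\log k)$ bits for the vectors and scalings;
- $O(q^2\log k)$ bits for the match on the free variables of $X_C$;
- $O((k/q)\log N)$ bits for the match on the chosen classes.

Over the entire chain, at most $|P|$ reserved variables of the sets $X_C$ are occupied. Each needs $O(\log k)$ bits. The total is
$$O\bigl(t^{12}\log k+(k/t)\log k\bigr)=o(k/\log k).$$

Multiply the results of the components along a balanced binary tree. Lemma 3.1 then gives the size and the height. ∎

### 3.3 Parallel Algorithm

*Proof of Theorem 2.1.* Apply Lemma 2.7 recursively to the initial instance, which has $O(n)$ nodes. Evaluate instances with at most one node directly. There are $O(1+\log n/\log N)$ rounds.

**Preparation.** Put $y=\lceil\sqrt n\rceil+k^2$. The interval $(y,2y]$ contains at least $2k$ primes, which we find by trial division with $O(y^2)$ work. We run the algorithm modulo $2k$ of them in parallel. Their product exceeds $n^k$, so Chinese remaindering recovers the count.

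We compute the types in Lemma 3.1 in advance, by brute force, for all sets $D$ and $P$ of the relevant sizes. If $H$ has more than $dk$ edges, or the bound of that lemma fails, then $H$ has a $K_h$ minor and we return zero. Otherwise, we need no further assumption on $H$. All of this, including the interpolation coefficients, fits within the claimed bounds.

**Work.** Give an instance with quota $\kappa$ the potential $\beta^\kappa\ge1$. By Lemma 2.7, the total potential of its children is at most $(k+1)N^{1/40}\beta^\kappa$. Hence round $i$ has at most $((k+1)N^{1/40})^i\beta^k$ instances. Those that are processed further have $O(n/N^{i/20})$ nodes each. The series is geometric, so the processed instances have total size
$$O(\beta^kn)=2^{o(k/\log k)}n.$$

An instance with $m$ nodes has $2^{o(k/\log k)}$ children. Each child needs $N^{O(1)}m$ work for its graph, and $O(m)$ tables from Lemma 3.2. The total work is thus $2^{O(k/\log k)}n$.

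**Depth of the graph operations.** The graphs and weights never depend on table entries, so we can treat them first. Apart from Lemma A.1 and prefix sums, every operation in a round acts on $N^{O(1)}$ nodes at a time. The hierarchy, the layers, and the chops in Lemma 3.2 take $O(\log^3N)$ depth. A round therefore takes $O(\log N\log n+\log^3N)$ depth. The sum over all rounds is
$$O(\log^2n+\log^4N)=O(\log^2n+k).$$

**Depth of the arithmetic.** The constant term of $g_C(\psi)$ is a product of at most $N$ earlier constant terms. We compute all constant terms directly, along with the weights, and treat them as inputs.

Every other gate computes a coefficient of a monomial $x^T$, or a summand of such a coefficient. Call $|T|$ its *degree*, which lies between $1$ and $O(k)$. Degrees add at products, and a sum has at least the degree of each of its inputs.

Number the layers of a circuit so that the inputs form layer $1$. Give inputs rank $1$, and give a gate of degree $\ell$ in layer $e$ the rank $\ell e$. These ranks satisfy the assumptions of Lemma B.1. So a circuit with $2^{O(k/\log k)}$ gates and height $k^{O(1)}$ can be evaluated with $2^{O(k/\log k)}$ work and $O(k)$ depth. We distinguish two cases.

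- If $\log n>k/\log k$, we evaluate each circuit from Lemma 3.2 separately. This takes $O(k)$ depth per round. Since $k<\log n\log N$, the total is $O(k+\log^2n)$.
- If $\log n\le k/\log k$, the entire recursion is one circuit with $2^{O(k/\log k)}$ gates and height $k^{O(1)}$. We evaluate it at once in $O(k)$ depth.

In both cases, the choices that lead to a gate of the circuit can be encoded in $O(k/\log k)$ bits. We assign processors to all such strings before building the circuit, and each group repeats the graph operations for its own string. Thus nested branching adds no depth. In the first case, listing the children of an instance takes another $O(k+\log n)$ depth per round, and the final sum takes $O(k+\log n)$ depth. ∎

## 4 Beyond Minor-Closed Families

Baker's technique applies to some families that exclude no minor. We show that a subexponential bound cannot hold for all of them.

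Let $\mathcal B$ consist of the graphs whose vertices can be given integer *positions* with two properties. Adjacent vertices have positions that differ by at most $2$, and any $x$ consecutive positions induce a graph of treewidth at most $2x+2$.

This family is closed under subgraphs, and a connected member of diameter $D$ has treewidth $O(D)$. A member with $m$ vertices also has treewidth $O(\sqrt m)$. To see this, remove the two consecutive residue classes of positions modulo $\lceil\sqrt m\rceil+2$ that contain the fewest vertices.

**Theorem 4.1.** *Under ETH, no algorithm decides subgraph isomorphism for targets in $\mathcal B$ in $2^{o(k)}n^{O(1)}$ time.*

*Proof.* Under ETH, there is an $\varepsilon>0$ such that 3-SAT with $\mu$ clauses cannot be solved in $O(2^{\varepsilon\mu})$ time [12]. Fix a constant $s\ge3$, and split the clauses into $s$ groups of size at most $\lceil\mu/s\rceil$.

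Create one position for each group. Create another for each triple $(x,g,g')$ such that $g<g'$ and the Boolean variable $x$ occurs in both groups. Number these positions $1,\dots,\ell$, where $\ell=O(s^2\mu)$.

The target has two *spine* vertices $(i,0),(i,1)$ at each position $i\le\ell$. For each group $g$ and each assignment $\alpha$ of its variables that satisfies it, add a *page*. The page is the square of a path on $2\ell$ vertices, placed at positions $1,\dots,2\ell$. Join its $i$-th vertex to:

- $(i,0)$, if $i$ is the position of $g$;
- $(i,\alpha(x))$, if $i=(x,g,g')$ for some $x,g'$;
- $(i,1-\alpha(x))$, if $i=(x,g',g)$ for some $x,g'$.

Removing the spine leaves treewidth at most $2$, so the target lies in $\mathcal B$. The pattern has one squared path on $2\ell$ vertices for each group $g$, with a pendant vertex at every position that mentions $g$.

No spine vertex lies in a triangle. Hence an occurrence maps each squared path isomorphically onto a page, in the same or in reversed order. The pendant vertices must go to the spine. The pendant vertex at the position of $g$ excludes reversal and forces a page of group $g$. The two pendant vertices at position $(x,g,g')$ have distinct images exactly when the chosen assignments agree on $x$. So the pattern occurs if and only if the formula is satisfiable.

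We have $k=O(s^3\mu)$ and $n=2^{3\mu/s}\mu^{O(1)}$. A running time of $2^{o(k)}n^c$ would solve 3-SAT in $2^{3c\mu/s+o(\mu)}$ time. This is a contradiction for $s>3c/\varepsilon$. ∎

## 5 Conclusion and Future Work

In every proper minor-closed family, subgraphs can be counted deterministically with low depth and with work that is linear in $n$ and ETH-optimal in $k$. Our constants are very large, and we made no attempt to reduce them.

We do not know whether the depth is optimal. In particular, the term $\log^2n$ might be reducible to $\log n$ at the same work. For special patterns such as paths, the algorithms of [21, 20] take $2^{\tilde O(\sqrt k)}n^{O(1)}$ time, and it remains open whether this exponent is possible with linear work. Finally, interpolation relies on cancellation, so our algorithm does not solve the weighted problems of [3].

## A Dividing a Graph into Small Components

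We alternate star contractions with splitting, following Czygrinow, Hańćkowiak, and Wawrzyniak [7] and Levi and Ron [17].

**Lemma A.1.** *Let $N=\Delta^{10}$ for an integer $\Delta\ge2$. In a $K_h$-minor-free graph with $m$ vertices, we can find $O(m/\Delta)$ vertices whose removal leaves components with at most $N$ vertices. This takes $N^{O(1)}m$ work and $O(\log N\log m+\log^3N)$ depth.*

*Proof.* We first show how to *split* a connected graph $C$ with $N<|C|\le N^3$. Apply Lemma 2.5 with $\sigma=\lambda=\Delta^2$, and remove $X$. Then chop $h$ times, always removing the smallest residue class. This removes $O(\Delta^8+|C|/\Delta^2)=O(|C|/\Delta^2)$ vertices and leaves components of size at most $|C|/\Delta^2$. After at most ten repetitions on the components larger than $N$, none is left. The depth is $O(\log^2N)$.

Now remove the $O(m/\Delta)$ vertices of degree greater than $\Delta$. Maintain a partition of the rest into connected clusters of size at most $N$, starting with singletons. Let $W$ be the number of edges between clusters. Contract the clusters, and weight the resulting edges by multiplicity.

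Each cluster selects a heaviest incident edge, with ties broken by a fixed order. The selected edges form a forest. The contracted graph has an orientation with out-degrees at most $2d$, and each edge is selected at most twice. So the forest has weight at least $W/(4d)$.

Root the forest, and divide its edges by the parity of their depth. The heavier half consists of stars of total weight at least $W/(8d)$. Merge each star. A merged cluster has at most $N+\Delta N^2\le N^3$ vertices. Split it if necessary, and turn the vertices removed by splitting into singleton clusters. The number of edges between clusters is now at most
$$\bigl(1-\tfrac1{8d}\bigr)W+O(m/\Delta).$$

Initially $W\le dm$, so $O(\log N)$ iterations give $W=O(m/\Delta)$. Remove the endpoints of these edges. Each iteration takes $N^{O(1)}m$ work and $O(\log m+\log^2N)$ depth. ∎

## B Evaluating Circuits of Small Rank

The following is a form of the depth reduction of Valiant, Skyum, Berkowitz, and Rackoff [23]. We include the proof because we need a parallel algorithm.

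**Lemma B.1.** *Suppose each of the $s$ gates of a circuit has a rank $\rho\in\{1,\dots,\tau\}$, and the gates of rank $1$ are exactly the inputs. Suppose each sum has larger rank than its inputs, and each product has rank at least the sum of the ranks of its inputs. Then all gates can be evaluated with $s^{O(1)}\log\tau$ work and $O(\log s\log\tau)$ depth.*

*Proof.* Draw an arc from each sum to each of its inputs, weighted by the coefficient. Draw an arc from each product to an input of maximum rank, weighted by the value of the other input. The weight $\omega(u,u')$ of an arc is a constant or the value of a gate of rank at most $\min\{\rho(u)/2,\ \rho(u)-\rho(u')\}$.

Let $[g:g']$ be the sum, over all paths from $g$ to $g'$, of the product of the arc weights. After stage $i$, we know $\operatorname{val}(g)$ whenever $\rho(g)\le2^i$, and $[g:g']$ whenever $\rho(g)-\rho(g')\le2^i$. Stage $0$ is immediate.

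Ranks decrease along arcs, so a path crosses each rank threshold between its ends exactly once. Stage $i+1$ first computes the new values by
$$\operatorname{val}(g)=\sum_{\rho(g)\ge\rho(u)>2^i\ge\rho(u')}[g:u]\ \omega(u,u')\ \operatorname{val}(u').$$
It then computes the new path sums by
$$[g:g']=\sum_{\rho(g)\ge\rho(u)>\rho(g')+2^i\ge\rho(u')\ge\rho(g')}[g:u]\ \omega(u,u')\ [u':g'].$$
Both sums range over arcs $(u,u')$. The weights in the first sum have rank at most $2^i$, and those in the second have rank at most $2^{i+1}$. So every term is known when it is needed. A stage takes $s^{O(1)}$ work and $O(\log s)$ depth. ∎
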